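\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\R{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\F{{\cal F}}
\def\pf{\noindent{\bf Proof.} }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Nearly sharp incidence bounds for three-dimensional families of lines in 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $m$ points and $n$ lines in $\R^3$, the lines taken from a three-dimensional algebraic family $T$ of constant degree. We prove:

\medskip\noindent{\bf (1)}
For any $\eps>0$, the number of incidences is
\[
O\left(m^{2/3+\eps}n^{1/2}+m^{1/2}n^{2/3+\eps}+m^{1/3}n^{2/3}s^{1/3}+m+n\right),
\]
where $s$ is the largest number of the points in a plane all of whose lines belong to $T$. For $m=n$ this lowers the exponent $6/5$ of Sharir and Solomon to $7/6+\eps$.

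\medskip\noindent{\bf (2)}
Up to $\eps$, the bound is best possible for all $m$, $n$ and $s$.

\medskip
As applications, we match the Solomon--Zhang lower bound for points and lines on a quadric in $\R^4$, up to $\eps$, whenever $m\ge n$, and we improve the bound on tangencies between circles and directed points. The proof replaces polynomial partitioning by a multiscale entropy argument. It makes no assumption on the spacing of the points or lines.
\end{abstract}

\section{Introduction}

\paragraph{The setup.}
The lines of 3-space form a four-dimensional variety, the Klein quadric. Let $T$ be a complex subvariety of it, of constant degree and of dimension at most three. Let $P$ be a set of $m$ points in $\R^3$, and let $L$ be a set of $n$ real lines that belong to $T$. We want to bound the number $I(P,L)$ of incidences. Call a plane a \emph{$T$-plane} if all its lines belong to $T$. In such a plane nothing better than the Szemer\'edi--Trotter bound~\cite{ST}, $O(m^{2/3}n^{2/3}+m+n)$, can hold.

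\paragraph{Background: The exponent $3/5$.}
Building on the work of Guth and Katz~\cite{GK}, Sharir and Solomon~\cite[Theorem 5.1]{SS} obtained, for irreducible nonlinear three-dimensional $T$, the bound
\begin{equation}\label{old}
I(P,L)=O\left(m^{3/5}n^{3/5}+(m^{11/15}n^{2/5}+m^{1/3}n^{2/3})s^{1/3}+m+n\right),
\end{equation}
assuming that no plane at all contains more than $s$ points. They applied it to lines on a quadric in $\R^4$, and asked to close the gap to the lower bound $\Omega(m^{2/3}n^{1/2})$ of Solomon and Zhang~\cite{SoZ}. The same leading term appears in the work of Sharir, Solomon and Zlydenko~\cite{SSZ} on curves with almost two degrees of freedom. Rudnev~\cite{Rud} proved the bound $O(m^{3/4}n^{1/2}+m+n)$ for regular linear complexes over general fields, and Maldague and Ortiz~\cite{MO} made progress on the related problem of circle tangencies under a spacing assumption. We know of no earlier improvement of the term $m^{3/5}n^{3/5}$ for arbitrary configurations.

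\paragraph{Our results.}
\begin{theorem}\label{main}
Let $T$, $P$, $L$ be as above, and suppose that no $T$-plane contains more than $s\ge0$ points of $P$. Then, for any $\eps>0$,
\[
I(P,L)=O\left(m^{2/3+\eps}n^{1/2}+m^{1/2}n^{2/3+\eps}+m^{1/3}n^{2/3}s^{1/3}+m+n\right),
\]
where the constant depends only on $\eps$ and the degree of $T$.
\end{theorem}
The first two terms are polynomially smaller than $m^{3/5}n^{3/5}$ throughout the range $n^{2/3}<m<n^{3/2}$ of exponents in which that term matters. The term $m^{11/15}n^{2/5}s^{1/3}$ is gone, only $T$-planes are restricted, and $T$ may be linear or reducible. Section~\ref{sec:lower} shows that the theorem is sharp up to $\eps$, and Section~\ref{sec:app} gives the applications.

Here is an overview of the proof. The pairs (point, line of $T$ through it) form a four-dimensional space with two motions: sliding the point and turning the line. Short motions, of size $\delta$, stay in boxes with sides $\delta,\delta,\delta^2,\delta^3$. Since $1+1+2+3=7$, one expects that a configuration in which all degrees are at least $k$ has at least $k^7$ incidences, whereas (\ref{old}) gives $k^6$. Two things stand in the way. The coordinates may be arranged on wildly different scales. In Section~\ref{sec:scales} we show that this would produce far more incidences than we need, so that a common unit of scale exists. Also, the points on a line and the lines through a point may look like fractals of different dimensions. In Section~\ref{sec:entropy} we handle this by counting both paths and three-legged stars.

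Several ideas are borrowed. Iterating over such boxes goes back to the Linnik--Karatsuba proof of Vinogradov's mean value theorem (see~\cite{Va}). The alternating paths and the commutator weights come from Christ~\cite{Ch} and Tao and Wright~\cite{TW}. Adding entropies over scales is in the spirit of Hochman and Shmerkin~\cite{HS}. The star count is an entropy form of the K\H{o}v\'ari--S\'os--Tur\'an argument, and Lemma~\ref{cube} adapts the proof of the joints theorem~\cite{KSS,Qu}.

\section{Reduction to a bound on degrees}\label{sec:red}

The first lemma is essentially \cite[Theorem 4.1]{SS}.

\begin{lemma}\label{low}
If $\dim T\le2$ then $I(P,L)=O(m^{1/3}n^{2/3}s^{1/3}+m+n)$.
\end{lemma}
\pf
We may assume that $T$ is irreducible, and use induction on its dimension, the case of dimension $0$ being trivial. If $T$ consists of the lines of a plane, apply~\cite{ST}. Otherwise let $V$ be the set of points of complex projective space that lie on infinitely many lines of $T$. It is a variety of constant degree, and $\dim V\le\dim T$. A point outside $V$ lies on $O(1)$ lines of $T$, and a line not in $V$ meets $V$ in $O(1)$ points. The lines of $T$ contained in $V$ form a proper subvariety of $T$, because a curve contains finitely many lines, and an irreducible surface with a two-dimensional family of lines is a plane. Apply induction to this subvariety. $\Box$

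\paragraph{Curvature and twist.}
From now on $T$ is irreducible and three-dimensional. In generic affine coordinates, every line of $L$ has the form
\[
y=ax+b,\qquad z=cx+d,
\]
concurrent lines of $L$ have distinct slopes $a$, and $T$ is given by an irreducible polynomial $\Phi(a,b,c,d)$ of constant degree. We may assume that $\Phi$ is real, since otherwise $L$ lies in the smaller variety $\Phi=\bar\Phi=0$. Also $\Phi_c\not\equiv0$. Indeed, fix $\ell\in T$ such that $T$ is not the set of all lines meeting $\ell$. Varying $c$ moves $\ell$ in a generic pencil containing $\ell$, and such a pencil is not contained in $T$.

Let $\F$ be the irreducible variety of pairs $(x,\ell)$ with $\ell\in T$. Incidences are real points of $\F$. Put $D=\Phi_c-x\Phi_d$ and $\sigma=-(\Phi_a-x\Phi_b)/D$, and consider the vector fields
\[
X=\partial_x,\qquad Y=\partial_a-x\partial_b+\sigma(\partial_c-x\partial_d)
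\]
on $\F$. The first slides the point along the line, and the second turns the line about the point. Define the \emph{curvature} $\kappa=Y\sigma$ and the \emph{twist} $\tau=X\sigma$. Where $D\ne0$, the functions $x,y,z,a$ are local coordinates, in which $X=\partial_x+a\partial_y+c\partial_z$ and $Y=\partial_a$. Since $Xc=0$ and $Yc=\sigma$, we get
\begin{equation}\label{brackets}
Z:=[Y,X]=\partial_y+\sigma\partial_z,\qquad [Y,Z]=\kappa\,\partial_z,\qquad [X,Z]=2\tau\,\partial_z .
\end{equation}

Call an incidence \emph{regular} if $\Phi_c$ and $D$ are nonzero there, and so is each of $\kappa,\tau$ that does not vanish identically on $\F$. The other incidences lie in a hypersurface of $\F$ of constant degree. So each line has $O(1)$ of them, except for the lines of a proper subvariety of $T$, which Lemma~\ref{low} handles.

A regular incidence $(p,\ell)$ lies on exactly one irreducible component of the variety of lines of $T$ through $p$. This component is a curve on which $a$ is not constant. Losing a constant factor, we keep for each $p$ only the incidences on one such curve $C_p$. We call the remaining incidences \emph{good}.

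Suppose first that $\kappa\equiv\tau\equiv0$. The plane $z=\sigma y+(c-\sigma a)x+(d-\sigma b)$ contains $\ell$, and its three coefficients are annihilated by $X$ and $Y$. Thus each point and each line is assigned one plane $\pi$, and good incidences occur only within the same plane. A $T$-plane with $m_\pi\le s$ points and $n_\pi$ lines contributes $O(s^{1/3}m_\pi^{1/3}n_\pi^{2/3}+m_\pi+n_\pi)$. Any other plane contributes $O(m_\pi+n_\pi)$, by Lemma~\ref{low}. H\"older's inequality now gives the theorem.

We therefore assume that $\kappa\not\equiv0$ or $\tau\not\equiv0$. A \emph{line of} a set of incidences is a line occurring in it, its \emph{degree} is the number of its occurrences, and likewise for points. Let $C_0$ be a sufficiently large constant.

\begin{proposition}\label{prop}
Let $E_0$ be a nonempty set of good incidences whose lines have degree at least $k\ge C_0$ and whose points have degree at least $r\ge C_0$. Then, for any $\eps>0$,
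\[
k^3r^3\min\{k,r\}=O(|E_0|^{1+\eps}).
\]
\end{proposition}

This implies Theorem~\ref{main}. Indeed, let $J$ be the number of good incidences, and put $k=J/(2n)$ and $r=J/(2m)$. If $\min\{k,r\}<C_0$ then $J=O(m+n)$. Otherwise, repeatedly deleting lines of degree below $k$ and points of degree below $r$ leaves a nonempty set $E_0$. Hence $J^7=O(m^3n^3\max\{m,n\}J^{1+\eps})$, and the theorem follows, as $J\le mn$.

We first prove a weaker estimate.

\begin{lemma}\label{cube}
Under the assumptions of Proposition~\ref{prop}, $\max\{k,r\}^3=O(|E_0|)$.
\end{lemma}
\pf
Let $F(x,y,z)$ be a nonzero polynomial of least degree vanishing at the points of $E_0$, so $\deg F=O(|E_0|^{1/3})$. View $F$ as a function on $\F$, and let $G$ be obtained from it by at most two applications of $X$ and $Y$. Up to a power of $D$, $G$ is a combination of $F$ and its partial derivatives, with polynomial coefficients of constant degree. So, unless it vanishes identically there, $G$ has $O(\deg F)$ zeros along a line and $O(1)$ zeros on a curve $C_p$.

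Suppose that $k$ exceeds a large multiple of $\deg F$. If $G$ vanishes on $E_0$, it then vanishes along all these lines and curves, so $XG$ and $YG$ vanish on $E_0$ too. By induction and (\ref{brackets}), $\nabla F$ vanishes at the points of $E_0$, contradicting minimality. Hence $k=O(|E_0|^{1/3})$.

For $r$, use a polynomial $F(a,b,d)$ of least degree vanishing at the lines of $E_0$. The two zero counts are interchanged, and $x,a,b,d$ are local coordinates because $\Phi_c\ne0$. $\Box$

\section{Choosing the scales}\label{sec:scales}

Put $\Gamma=|E_0|$. We may assume that $\Gamma$ is large and, by Lemma~\ref{cube}, that $k,r\ge\Gamma^{\eps/4}$. We choose three constants in order: a large integer $R$, a small $\eta>0$, and a large integer $A$. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ may depend on $\eps$ and $\deg T$, but \emph{not} on $R,\eta,A$. The symbols $\lesssim$ and $\gtrsim$ hide a power of $\log\Gamma$, which may depend on all the constants. Put $K=\lceil\Gamma^\eta\rceil$.

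\paragraph{Levels.}
Take an interval containing the $x$-coordinates of all points of $E_0$. Split it into $K$ half-open intervals that share these values as evenly as possible, and repeat. After $\lceil1/\eta\rceil$ levels each interval contains at most one value. For an incidence $e$, let $U_i(e)$ be the level-$i$ interval containing its $x$. Construct intervals $V_j(e)$ for the slopes $a$ in the same way. Put
\[
\alpha_i(e)=-\log|U_i(e)|,\qquad\beta_j(e)=-\log|V_j(e)| .
\]
The level-$i$ \emph{line class} of $e$ consists of the incidences of $E_0$ with the same line and the same $U_i$. Its level-$j$ \emph{point class} consists of those with the same point and the same $V_j$.

Color $e$ by the following data.
\begin{itemize}
\item The powers of two $k_i$ and $r_j$ such that its classes have sizes in $[k_i,2k_i)$ and $[r_j,2r_j)$.
\item The numbers $\min\{\lfloor A\Delta/\Delta'\rfloor,A^2\}$, for all $\Delta,\Delta'$ of the form $\alpha_{i'}-\alpha_i$ with $i<i'$, or $\beta_{j'}-\beta_j$ with $j<j'$.
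\end{itemize}
Some color class $E_1$ has size $\gtrsim\Gamma$. An inequality $\Delta\ge\Delta'$ holds either throughout $E_1$ or nowhere on it.

The set $E_1$ meets at most $K\Gamma/k_i$ line classes of level $i+1$, so $k_i\lesssim Kk_{i+1}$. We can therefore keep a subsequence of the levels, renumbered $-1,0,\ldots,N$, such that
\[
k_{-1}\ge k/2,\qquad K\le k_{i-1}/k_i\le K^3,\qquad K\le k_N<K^4 .
\]
Do the same for the $r_j$, with levels $-1,0,\ldots,N'$. Both $N$ and $N'$ are $\Omega(1/\eta)$ and at most $1/\eta$. The \emph{weight} of a level is $\log_\Gamma(k_{i-1}/k_i)$, respectively $\log_\Gamma(r_{j-1}/r_j)$. It is at most $4\eta$.

A nonempty set $E\subseteq E_1$ is \emph{$(i,j)$-full} if all its incidences have the same $U_i$ and the same $V_j$, its lines have degree $\gtrsim k_i$, and its points have degree $\gtrsim r_j$. We will pass to subsets only a bounded number of times, so the logarithmic losses are harmless.

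\begin{lemma}\label{select}
The set $E_1$ contains a $(-1,-1)$-full set. Moreover, let $E$ be $(i,j)$-full.

\noindent(a) Let $i'\ge i$ and $j'\ge j$. Partition a subset $E'\subseteq E$ of size $\gtrsim|E|$ into cells, so that each level-$i'$ line class and each level-$j'$ point class meets $O(1)$ cells. Then some cell contains an $(i',j')$-full set.

\noindent(b) $E$ contains an $(i,j)$-full set in which any two incidences are joined by a walk of length $O(\log\Gamma)$ in $E$. (Consecutive incidences of a walk share a point or a line.)
\end{lemma}
\pf
(a) Refine the cells according to $U_{i'}$ and $V_{j'}$, which splits no class of these levels. There are $\lesssim|E|/k_i$ lines, each with at most $2k_i/k_{i'}$ level-$i'$ classes meeting $E$. So $\lesssim|E'|/k_{i'}$ pairs (cell, line) occur, and similarly $\lesssim|E'|/r_{j'}$ pairs (cell, point). Repeatedly delete the incidences of any pair that has less than a third of the initial average for its kind. Something survives, and the survivors in any one cell form a full set. The same pruning applies to $E_1$, which has at most $\Gamma/k_{-1}$ lines and $\Gamma/r_{-1}$ points.

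(b) Let $E^h$ consist of the incidences within $h$ steps of a fixed one. For some $h=O(\log\Gamma)$ we have $|E^{h+1}|\le2|E^h|$. Then $E^h$ has $\lesssim|E^h|/k_i$ lines and $\lesssim|E^h|/r_j$ points. Prune it as before. $\Box$

\medskip
The next lemma uses only the planar relation $y-b=ax$. This relation is symmetric under $(x,y)\leftrightarrow(a,-b)$, so the lemma also holds with the roles of points and lines interchanged.

\begin{lemma}\label{crude}
Let $E$ be $(i,j)$-full, let $i'>i+1$ and $j'\ge j$, and suppose that $\beta_{j'}-\beta_j\le\alpha_{i'}-\alpha_{i+1}$. Then $E$ contains an $(i',j)$-full set of size $\lesssim|E|\,r_{j'}/r_j$.
\end{lemma}
\pf
For $e,e_1\in E$ on the same line, say that $e_1$ is \emph{far from} $e$ if its $x$-coordinate is at distance at least $|U_{i+1}(e)|$ from $U_{i+1}(e)$. If $|U_{i+1}(e_1)|\ge|U_{i+1}(e)|$ and $e_1$ is not far from $e$, there are only $O(1)$ possibilities for $U_{i+1}(e_1)$. They account for a fraction $\lesssim1/K$ of the incidences on the line. So, on each line, a fraction at least $1/2-o(1)$ of the ordered pairs are far. Let $E'$ consist of those $e$ from which at least a fifth of the incidences of $E$ on its line are far. Then $|E'|\ge|E|/4$.

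Put $\mu=|V_j|$ and fix $a_0\in V_j$. Partition $E'$ first by the interval $U_{i'}$, of length $\lambda'$ say, and then by $\lfloor(y-a_0x)/(\lambda'\mu)\rfloor$. A point lies in one cell, and a level-$i'$ line class meets $O(1)$ cells. By Lemma~\ref{select}(a) it suffices to bound the size of each cell.

Fix a cell, let $L'$ be its set of lines, and let $\lambda$ be the length of its interval $U_{i+1}$. Consider a point $p_1$ of $E$ whose $x$-coordinate is at distance at least $\lambda$ from that interval. The slopes of the lines of $L'$ through $p_1$ differ by $O(\mu\lambda'/\lambda)$. By assumption, every line of $L'$ has $|V_{j'}|\ge\mu\lambda'/\lambda$. So these lines use $O(1)$ intervals $V_{j'}$, and $p_1$ has $O(r_{j'})$ incidences of $E$ with them. There are $\lesssim|E|/r_j$ points $p_1$, and they account for at least a fifth of the degree of each line of $L'$. Hence the sum of these degrees, which bounds the size of the cell, is $\lesssim|E|r_{j'}/r_j$. $\Box$

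\medskip
Since a nonempty set cannot shrink by a factor of more than $\Gamma$, this lemma severely restricts the \emph{gaps} $\alpha_i-\alpha_{i-1}$ and $\beta_j-\beta_{j-1}$, for $i,j\ge1$.

\begin{lemma}\label{unit}
There are a $(0,0)$-full set $E_2$, numbers $u>0$ and $\xi\in[\eta/3,R^{-3}]$, and numbers $\gamma_1,\ldots,\gamma_N,\gamma'_1,\ldots,\gamma'_{N'}\in(0,u]$ with the following properties. Call those equal to $u$ \emph{long}, and define the \emph{positions} of the levels by $\bar\alpha_i=\gamma_1+\cdots+\gamma_i$ and $\bar\beta_j=\gamma'_1+\cdots+\gamma'_j$.

\noindent(a) Both $\bar\alpha_N$ and $\bar\beta_{N'}$ are $\Theta(u/\xi)$, and at most $2/(R^2\xi)$ of the numbers are long.

\noindent(b) The levels with positions in any interval of length $u$ have total weight $O(\xi)$.

\noindent(c) For $e\in E_2$, each gap of $e$ whose number $\gamma_i$ or $\gamma'_j$ is not long differs from that number by at most $\eta u/10$.
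\end{lemma}
\pf
Fix $e^*\in E_1$, and let $\alpha_i$, $\beta_j$ and the gaps refer to $e^*$. For $v>0$ put
\[
B_X(v)=1+\sum_{i=1}^N\min\Big\{\frac{\alpha_i-\alpha_{i-1}}v,1\Big\},\qquad
\nu_X(i,v)=\#\{i'\ge i:\alpha_{i'}-\alpha_i\le v\}.
\]
Define $B_Y$ and $\nu_Y$ in the same way from the $\beta_j$, and put $B=B_X+B_Y$.

A \emph{window} is an interval $[\alpha_{i_1},\alpha_{i_2}]$ with $0\le i_1<i_2$. For windows with disjoint interiors and lengths $v_1,v_2,\ldots$, and for any $j\ge0$, we claim that
\begin{equation}\label{windows}
\sum_h\nu_Y(j,v_h)=O(1/\eta).
\end{equation}
Take every other window, from left to right, and apply Lemma~\ref{crude} to each, with $i=i_1-1$, $i'=i_2$ and $j'$ maximal. Move between these levels by Lemma~\ref{select}(a), with a single cell. Each application shrinks the set by a factor $\gtrsim K^{\nu_Y(j,v_h)-1}$. As $K\ge\Gamma^\eta$ and there are at most $1/\eta$ windows, (\ref{windows}) follows.

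Greedily, one finds at least $B_X(v)/2-1$ windows of length at least $v$ with disjoint interiors. Thus $\nu_Y(j,v)B_X(v)=O(1/\eta)$. Also greedily, $\beta_0,\ldots,\beta_{N'}$ split into at most $B_Y(v)$ consecutive groups of diameter at most $v$. By Cauchy--Schwarz, the average of $\nu_Y(j,v)$ over $j$ is at least $N'/(2B_Y(v))$. Therefore $B_X=O(B_Y)$, and by symmetry both are $\Theta(B)$. We conclude that
\begin{equation}\label{two}
\nu_X(i,v),\ \nu_Y(j,v)=O\Big(\frac1{\eta B(v)}\Big),\qquad\sum_{\text{all gaps }\gamma}\frac1{B(\gamma)}=O(1).
\end{equation}
The second estimate comes from applying (\ref{windows}) to single gaps and averaging over $j$, together with the symmetric argument.

The function $B$ decreases continuously from $N+N'+2$ to $2$. If $\eta$ is small enough, we can pick $u_l$ with $B(u_l)=R^l$, for $1\le l\le R^3+2$. Suppose that, for every $2\le l\le R^3+1$, more than $2R^{l-1}$ gaps are at least $u_{l+1}$. At most $R^{l-1}$ gaps are at least $u_{l-1}$, so those in $[u_{l+1},u_{l-1})$ contribute at least $R^{-2}$ to the sum in (\ref{two}). Each gap is counted for at most two values of $l$, so the sum is at least $R/2$. This is impossible for large $R$.

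Hence, for some $l\ge2$, at most $2R^{l-1}$ gaps are at least $u:=u_{l+1}$. Put $\xi=1/B(u)=R^{-l-1}$, and let $\gamma_i,\gamma'_j$ be the gaps of $e^*$ truncated at $u$. Then (a) holds, and (b) follows from (\ref{two}).

By (a), some $\gamma_{i^*}$ and some $\gamma'_{j^*}$ lie in $[\eta u,u)$. For $e\in E_1$, the corresponding gap $\gamma_{i^*}(e)$ depends only on the point of $e$, and $\gamma'_{j^*}(e)$ depends only on its line. The coloring fixes their ratio up to an additive error $1/A$. Partition a $(-1,-1)$-full set according to $\lfloor\sqrt A\log\gamma_{i^*}(e)\rfloor$. Each point lies in one cell and, for large $A$, each line meets at most two. Lemma~\ref{select}(a) gives a $(0,0)$-full set $E_2$ on which $\gamma_{i^*}(e)$ is constant up to a factor $1+O(A^{-1/2})$. Multiply $u$ and all the $\gamma_i,\gamma'_j$ by a common factor, so that $\gamma_{i^*}$ is one of these values. This preserves (a) and (b). The coloring fixes, up to $1/A$, the ratio of every gap that is not long to $\gamma_{i^*}(e)$, so (c) holds for large $A$. $\Box$

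\section{An entropy estimate}\label{sec:entropy}

This section treats one scale. Entropy $H$ is taken to base $\Gamma$, so all entropies below are $O(1)$. For a real vector $\mathbf z$, let $[\mathbf z]_\delta$ be the cell containing it in the grid of side $\delta$.

Let $(p,\ell)$ be uniformly distributed on a set $E\subseteq E_1$. Let $0<\rho<1$ and $\delta=\rho^R$. Suppose that the points carry real coordinates $(x,y,w)$ and the lines carry real coordinates $(a,b,v)$, with $x,a\in[0,1]$, such that on $E$
\begin{equation}\label{model}
y-b=ax,\qquad|w-v-ax^2-\vartheta a^2x|\le\delta^3,
\end{equation}
for a fixed $\vartheta\in[-1,1]$. We write $[p]_\delta$ and $[\ell]_\delta$ for the cells of these coordinate vectors. We make two assumptions.
\begin{description}
\item[(H1)] Given $\ell$, any interval of length $\rho^3$ contains $x$ with probability at most $K^{-1/2}$. The same holds for $a$ given $p$. (In particular, $\rho^3\le2K^{-1/2}$.)
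\item[(H2)] There are nonnegative $f,g,g'=O(R\xi)$ such that, for $0\le q\le R$ and up to errors $O((q+1)\xi)$,
\[
H([x]_{\delta/\rho^q}\mid\ell)\ge f,\qquad H([a]_{\delta/\rho^q}\mid p)\ge g,\qquad H([a]_{\delta^2/\rho^q}\mid p,[a]_\delta)\ge g'.
\]
\end{description}
Let $\bar x$ be the left endpoint of $[x]_\delta$, and put
\[
\Pi(p)=\big([x]_\delta,\ [y]_\delta,\ [w-2\bar xy]_{\delta^2}\big),\qquad M(f,g)=\max\{g,(f+g)/2\}.
\]

\begin{lemma}\label{entropy}
(a) $H([\ell]_\delta)\ge f+g+M(f,g)-O(\xi)$.

\noindent(b) If $|\vartheta|\le\delta$, then $H(\Pi(p))\ge2f+g'+M(f,g)-O(\xi)$.
\end{lemma}
\pf
We say that one random variable \emph{determines} another if, outside an event of probability $O(K^{-1/2})$, each value of the first leaves $O(1)$ possibilities for the second. The conditional entropy is then $o(1)$, which we absorb in $O(\xi)$.

\paragraph{Inverting polynomial maps.}
Suppose that random variables in $[-1,1]$ are drawn in turn, each satisfying the bound in (H1) given the earlier ones. Then a polynomial in them, of constant degree and with a coefficient of absolute value at least $1$, has absolute value at least $\rho^{O(1)}$ with probability $1-O(K^{-1/2})$. In one variable, this holds as soon as the variable is at distance at least $\rho^3$ from the real parts of the roots. The general case follows one variable at a time.

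Now let $\Psi$ be a polynomial map of constant degree between spaces of equal dimension, with bounded first and second derivatives in the region considered. Suppose that its Jacobian at a random input $\mathbf z$ is a polynomial of the kind just described. Then there is an absolute constant $C\ge3$ such that, for $\delta_*\le\rho^{3C}$,
\begin{equation}\label{inverse}
\text{an $O(\delta_*)$-approximation to $\Psi(\mathbf z)$ determines }[\mathbf z]_{\delta_*/\rho^C}.
\end{equation}
Indeed, when the Jacobian is at least $\rho^{C-1}$ in absolute value, the inverse function theorem places $\mathbf z$ within $\delta_*/\rho^C$ of a nondegenerate exact preimage of the approximation. By B\'ezout's theorem there are $O(1)$ such preimages.

\paragraph{Neighbors.}
For integers $0\le q\le R/C-3$, put
\[
\delta_q=\delta/\rho^{Cq},\qquad\Lambda_q=H([\ell]_{\delta_q}),\qquad G_q=H([a]_{\delta_q}\mid[p]_{\delta_q}),
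\]
and define $\delta_{q+1},\Lambda_{q+1}$ by the same formulas. Fix $q$. In (\ref{nb})--(\ref{star}) we omit errors $O((q+1)\xi)$. By (H2), $G_q\ge g$ up to such an error.

Given $\ell$, draw a random point $p$ of $\ell$ in $E$. Then draw a fresh incidence $(p',\ell')$ of $E$, conditioned on $[p']_{\delta_q}=[p]_{\delta_q}$. We call $\ell'=(a',b',v')$ a \emph{neighbor} of $\ell$. It has the same distribution as $\ell$. Given all earlier choices, $a'$ satisfies the bound in (H1), since its law is a mixture of laws to which (H1) applies, and $[a']_{\delta_q}$ has conditional entropy $G_q$. With $\Delta=a'-a$, (\ref{model}) gives
\begin{equation}\label{move}
b'=b-x\Delta+O(\delta_q),\qquad v'=v-x^2\Delta-\vartheta x(a'^2-a^2)+O(\delta_q).
\end{equation}
By the first equation, $\ell$ and $[\ell']_{\delta_q}$ determine $[x]_{\delta_{q+1}}$. Hence
\begin{equation}\label{nb}
H([\ell']_{\delta_q}\mid\ell)\ge f+G_q.
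\end{equation}

\paragraph{Paths.}
Draw a second point $p_1=(x_1,y_1,w_1)$ of $\ell$, independently given $\ell$. Given $p_1$, (\ref{model}) and (\ref{move}) express $\ell'$, up to $O(\delta_q)$, as a polynomial function of $(a,x,a')$. Its Jacobian is
\[
\pm\Delta(x-x_1)(x-x_1+\vartheta\Delta).
\]
By (\ref{inverse}), $p_1$ and $[\ell']_{\delta_q}$ determine $[a]_{\delta_{q+1}}$, $[x]_{\delta_{q+1}}$ and $[a']_{\delta_q}$. The chain rule and (H2) give
\begin{equation}\label{path}
\Lambda_q\ge H([\ell']_{\delta_q}\mid p_1)\ge g+f+G_q.
\end{equation}

\paragraph{Stars.}
Draw three neighbors $\ell_1,\ell_2,\ell_3$ of $\ell$, independently given $\ell$, with parameters $x_h$ and $\Delta_h=a_h-a$. By (\ref{move}), their nine coordinates are, up to $O(\delta_q)$, polynomial functions of $a,b,v,x_1,x_2,x_3,a_1,a_2,a_3$. Eliminating the columns of the $a_h$ and the $x_h$ shows that the Jacobian is
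\[
\pm\Delta_1\Delta_2\Delta_3\,\det\big(1,\ \ 2x_h+\vartheta\Delta_h,\ \ x_h^2+\vartheta x_h\Delta_h\big)_{h=1,2,3}.
\]
The coefficient of $\Delta_1\Delta_2\Delta_3x_2x_3^2$ is $\pm2$. So the three cells $[\ell_h]_{\delta_q}$ determine $[\ell]_{\delta_{q+1}}$, and their mutual information with $\ell$ is at least $\Lambda_{q+1}-o(1)$. Their joint entropy is at most $3\Lambda_q$, and given $\ell$ it is at least $3(f+G_q)$, by (\ref{nb}) and conditional independence. Thus
\begin{equation}\label{star}
\Lambda_q\ge f+G_q+\Lambda_{q+1}/3.
\end{equation}
Iterate (\ref{star}) over $1\le q\le R/C-3$, using $G_q\ge g-O((q+1)\xi)$. The errors add up to $O(\xi)$, and so does the omitted tail $O(3^{-R/C}R\xi)$ of the geometric series. We get $\Lambda_1\ge\frac32(f+g)-O(\xi)$. Now (\ref{path}) and (\ref{star}), with $q=0$, yield
\begin{equation}\label{key}
\Lambda_0-G_0\ge f+M(f,g)-O(\xi).
\end{equation}
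This proves (a).

\paragraph{The thin boxes.}
Write $\Pi=\Pi(p)$. It determines $[p]_\delta$, and together with $[a]_\delta$ it determines $[\ell]_\delta$. Therefore
\[
H(\Pi)+G_0\ge H(\Pi,[\ell]_\delta)-o(1)=\Lambda_0+H(\Pi\mid[\ell]_\delta)-o(1).
\]
Take $p_1$ as above. The pair $(p_1,[a]_\delta)$ determines $[\ell]_\delta$, so
\[
H(\Pi\mid[\ell]_\delta)\ge H(\Pi\mid p_1,[a]_\delta)-o(1).
\]
Since $|\vartheta|\le\delta$, (\ref{model}) gives
\[
w-2\bar xy=w_1-2\bar xy_1-a(x_1-\bar x)^2+\vartheta a^2(\bar x-x_1)+O(\delta^2).
\]
Given $[a]_\delta$, the term $\vartheta a^2$ is known up to $O(\delta^2)$. Also, $|x_1-\bar x|\ge\rho^3$ with probability $1-O(K^{-1/2})$. So $\Pi$, $p_1$ and $[a]_\delta$ determine $[a]_{\delta^2/\rho^6}$, as well as $[x]_\delta$. Hence
\[
H(\Pi\mid p_1,[a]_\delta)\ge H([a]_{\delta^2/\rho^6}\mid p_1,[a]_\delta)+H([x]_\delta\mid\ell)-o(1)\ge g'+f-O(\xi).
\]
Combining these inequalities with (\ref{key}) proves (b). $\Box$

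\section{Incidences in a three-dimensional family of lines}

We now prove Proposition~\ref{prop}. We descend through the levels in steps of equal length, keeping a full set, and use Lemma~\ref{entropy} to show that this set shrinks quickly.

\paragraph{Steps.}
Use the notation of Lemma~\ref{unit}, and put $\rho=\exp(-u)$ and $\delta=\rho^R$. Let $i_t$ and $j_t$ be the first levels of the two sequences with position at least $tRu$. Put
\[
f_t=\log_\Gamma(k_{i_t}/k_{i_{t+1}}),\qquad g_t=\log_\Gamma(r_{j_t}/r_{j_{t+1}}).
\]
Both are $O(R\xi)$. Let $t^*=\Theta(1/(R\xi))$ be the largest integer with $(t^*+7)Ru\le\min\{\bar\alpha_N,\bar\beta_{N'}\}$. We construct nested $(i_t,j_t)$-full sets $S_t$, for $0\le t\le t^*$, starting with $S_0=E_2$.

Step $t$ is \emph{tame} if no long gap of either sequence overlaps the range of positions $[(t-1)Ru,(t+7)Ru]$. Only $O(1/(R^2\xi))$ steps are not tame. At such a step we obtain $S_{t+1}$ from Lemma~\ref{select}(a), with a single cell.

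Consider a run of consecutive tame steps. At its start, the current set has a single $U_{i_t}$ and a single $V_{j_t}$. By Lemma~\ref{unit}(c), there are $\lambda,\mu>0$ such that
\begin{equation}\label{lengths}
\bar\alpha_i\le\log\frac\lambda{|U_i(e)|}\le\bar\alpha_i+u,\qquad
\bar\beta_j\le\log\frac\mu{|V_j(e)|}\le\bar\beta_j+u,
\end{equation}
for all $e$ in that set and all subsequent levels in the ranges of the run. Put $\lambda_t=\lambda\delta^t$ and $\mu_t=\mu\delta^t$, so that $|U_{i_t}|\le\lambda_t$ and $|V_{j_t}|\le\mu_t$.

Let $t$ belong to the run, and consider any $(i_t,j_t)$-full subset of $S_t$, with $x$ and $a$ measured in units of $\lambda_t$ and $\mu_t$. An interval of length $\rho^q$ meets $O(1)$ of its intervals $U_i$, provided that $\bar\alpha_i\le(tR+q-1)u$. For such $i\ge i_t$, it therefore contains a fraction $\lesssim k_i/k_{i_t}$ of the incidences of any line. The same holds for slopes. Taking $q=3$ and $i=i_t+1$ gives (H1). By Lemma~\ref{unit}(b), we also get (H2), with $(f,g,g')=(f_t,g_t,g_{t+1})$. For its third inequality, subtract $H([a]_\delta\mid p)\le g_t+o(1)$ from the lower bound for $H([a]_{\delta^2/\rho^q}\mid p)$; this upper bound holds because each point has $O(\Gamma^{g_t})$ classes of level $j_{t+1}$. In the same way, an $(i_t,j_{t+1})$-full subset, with units $\lambda_t$ and $\mu_{t+1}$, satisfies (H1) and (H2) with $(f_t,g_{t+1},g_{t+2})$. All this is symmetric in points and lines.

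\paragraph{Making the curvature and the twist nearly constant.}
Let $t_0$ be the first tame step. We spend the six steps starting at $t_0$ on this task. We ignore whichever of $\kappa,\tau$ vanishes identically.

On each line, $D$, $\kappa$ and $\tau$ have zeros or poles at $O(1)$ complex values of $x$. On each $C_p$, there are $O(1)$ values of $a$ over which these functions have a zero or a pole, or $C_p$ is not an unramified cover of the $a$-line. Delete every incidence whose $x$ is within $\rho^3\lambda_{t_0}$, or whose $a$ is within $\rho^3\mu_{t_0}$, of such a value for its line or point. By (H1), only a fraction $o(1)$ of $S_{t_0}$ is lost. Each remaining point class of level $j_{t_0+6}$ lies over a disk on which $C_p$ splits into $O(1)$ holomorphic branches. Keep only its most popular branch. Then Lemma~\ref{select}(a) gives an $(i_{t_0+6},j_{t_0+6})$-full set.

If an algebraic function $\psi$ of constant degree is holomorphic and nonzero on a disk of radius $h$, then $|\psi'/\psi|=O(1/h)$ on the concentric disk of radius $h/2$. Indeed, the zero set of $\operatorname{Re}\psi$ on any segment has $O(1)$ components, so $\operatorname{Im}\log\psi$ has oscillation $O(1)$, and the gradient estimate for harmonic functions applies.

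Call the segment spanned by the remaining incidences of a line, or the piece of the chosen branch over the interval spanned by the remaining slopes at a point, an \emph{arc}. On each arc, $\kappa$ and $\tau$ vary by a factor $1+O(\delta^6/\rho^3)=1+O(\delta^5)$. Apply Lemma~\ref{select}(b), and call the result $S_{t_0+6}$. There are now real constants $\kappa_0,\tau_0$, not both zero, such that
\begin{equation}\label{const}
\kappa=\kappa_0(1+O(\delta^5\log\Gamma)),\qquad\tau=\tau_0(1+O(\delta^5\log\Gamma))
\end{equation}
on all the arcs. This persists in all later sets.

\paragraph{The normal form.}
Let $E$ be one of the later full sets, with $x\in[x_0,x_0+\lambda']$ and $a\in[a_0,a_0+\mu']$. Change coordinates by
\[
(x,y,z)\mapsto\Big(\frac{x-x_0}{\lambda'},\ \frac{y-a_0x}{\lambda'\mu'},\ \frac zh\Big).
\]
Now $x,a\in[0,1]$, and $\tau_0,\kappa_0$ become $\tau_1=\tau_0\lambda'^2\mu'/h$ and $\kappa_1=\kappa_0\lambda'\mu'^2/h$. Choose $h$ so that whichever of $\tau_1$ and $\kappa_1/2$ is larger in absolute value equals $1$. Pass to a subset as in Lemma~\ref{select}(b).

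Along arcs, $d\sigma=\tau\,dx+\kappa\,da$, $dc=\sigma\,da$ and $db=-x\,da$. Integrating along walks of length $O(\log\Gamma)$ and using (\ref{const}), we find constants $\sigma_0,c_0$ such that, on these walks,
\begin{align*}
\sigma&=\sigma_0+\tau_1x+\kappa_1a+O(\delta^5\log^2\Gamma),\\
c&=c_0+\sigma_0a+\kappa_1a^2/2-\tau_1b+O(\delta^5\log^3\Gamma).
\end{align*}
Put $w=z-c_0x-\sigma_0y+\tau_1xy$, a function of the point, and $v=d-\sigma_0b$, a function of the line. Since $z-d=cx$ and $y-b=ax$, and since $\delta\le\rho^3\le2K^{-1/2}$, we get
\[
|w-v-\tau_1ax^2-(\kappa_1/2)a^2x|\le\delta^3 .
\]
If $\tau_1=1$, this is (\ref{model}), with $\vartheta=\kappa_0\mu'/(2\tau_0\lambda')$. If $\kappa_1/2=1$, it becomes (\ref{model}) after interchanging $(x,y,w)$ and $(a,-b,-v)$.

\paragraph{A tame step.}
Consider a run of tame steps, from $t_0+6$ on. The ratio $\mu_t/\lambda_t$ is constant along it, so the same case of the normal form occurs at the start of each of its steps. Suppose that this is the case $\tau_1=1$.

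We use the following observation. If a partition of $E$ has entropy at least $h$, then a fraction at least $\xi$ of $E$ lies in cells of size at most $\Gamma^{-h+\xi}|E|$. This holds because each cell has relative size at least $1/\Gamma$.

First put $S_t$ in normal form, with units $\lambda_t,\mu_t$, and partition it by $[\ell]_\delta$. A line lies in one cell. By (\ref{model}), a point class of level $j_{t+1}$ meets $O(1)$ cells. Lemma~\ref{entropy}(a), the observation, and Lemma~\ref{select}(a) give an $(i_t,j_{t+1})$-full set $S'$ with
\[
\log_\Gamma(|S_t|/|S'|)\ge f_t+g_t+M(f_t,g_t)-O(\xi).
\]
Next put $S'$ in normal form, with units $\lambda_t,\mu_{t+1}$. Now $|\vartheta|\le\delta$. Partition by $\Pi(p)$, so a point lies in one cell. Along a line,
\[
w-2\bar xy=v-2\bar xb-a\bar x^2+a(x-\bar x)^2+\vartheta a^2x+O(\delta^3),
\]
which varies by $O(\delta^2)$ within one cell $[x]_\delta$. So a line class of level $i_{t+1}$ meets $O(1)$ cells. Lemma~\ref{entropy}(b) gives, in the same way, an $(i_{t+1},j_{t+1})$-full set $S_{t+1}$ with
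\[
\log_\Gamma(|S'|/|S_{t+1}|)\ge2f_t+g_{t+2}+M(f_t,g_{t+1})-O(\xi).
\]
Add the two estimates, using either of the two terms in $M$. Up to $O(\xi)$, we find that $\log_\Gamma(|S_t|/|S_{t+1}|)$ is at least each of
\[
3f_t+2g_t+g_{t+1}+g_{t+2}\qquad\text{and}\qquad4f_t+\tfrac32g_t+\tfrac12g_{t+1}+g_{t+2}.
\]
Summed over the run, these are $3\sum f_t+4\sum g_t$ and $4\sum f_t+3\sum g_t$, up to a boundary error $O(R\xi)$. In the case $\kappa_1/2=1$ we interchange the roles of points and lines, and obtain the same two sums.

\paragraph{Putting it all together.}
There are $O(1/(R\xi))$ steps, each with an error $O(\xi)$. The runs, the steps that are not tame, and the six special steps number $O(1/(R^2\xi))$, and each costs $O(R\xi)$. Hence, with $F=\sum_{t<t^*}f_t$ and $G=\sum_{t<t^*}g_t$,
\[
1-\log_\Gamma|S_{t^*}|\ge3F+3G+\max\{F,G\}-O(1/R).
\]
Suppose that $\bar\alpha_N\le\bar\beta_{N'}$. The levels beyond $i_{t^*}$ have total weight $O(R\xi)$, and we may take $\eta\le1/R$, so $F\ge\log_\Gamma k-O(1/R)$. All degrees in $S_{t^*}$ are $\gtrsim K$, so Lemma~\ref{cube} applies to it and gives
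\[
\log_\Gamma|S_{t^*}|\ge3\log_\Gamma r_{j_{t^*}}-o(1)\ge3(\log_\Gamma r-G)-O(1/R).
\]
Altogether, $k^4r^3\le\Gamma^{1+O(1/R)}$. If $\bar\alpha_N>\bar\beta_{N'}$ we get $k^3r^4\le\Gamma^{1+O(1/R)}$ instead. Taking $R$ large in terms of $\eps$ completes the proof of Proposition~\ref{prop}, and of Theorem~\ref{main}. $\Box$

\section{Lower bounds}\label{sec:lower}

Write $[h]=\{1,\ldots,h\}$, and let $k,r$ be positive integers. In the first two examples no affine plane is a $T$-plane, so $s=0$. Both are standard lattice constructions, and the second is a variant of the one in~\cite{SoZ}.

\medskip\noindent{\bf (i)}
Let $T$ be given by $c=b$. Take the lines with $(a,b,d)\in[r]\times[kr]\times[k^2r]$, and $P=[k]\times[2kr]\times[2k^2r]$. Then $m=4k^4r^2$, $n=k^3r^3$, and $I(P,L)=k^4r^3=\Theta(m^{1/2}n^{2/3})$. This covers the range $n^{2/3}\le m\le n^{4/3}$.

\medskip\noindent{\bf (ii)}
Let $T$ be given by $c=a^2$. Take $(a,b,d)\in[r]\times[kr]\times[kr^2]$, and $P=[k]\times[2kr]\times[2kr^2]$. Then $m=4k^3r^3$, $n=k^2r^4$, and $I(P,L)=k^3r^4=\Theta(m^{2/3}n^{1/2})$. This covers the range $n^{3/4}\le m\le n^{3/2}$.

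\medskip\noindent{\bf (iii)}
Let $T$ consist of the lines parallel to the $xy$-plane, and let $s\le m$. In each of about $m/s$ horizontal planes, place an extremal planar configuration of $s$ points and about $ns/m$ lines. This gives $\Omega(m^{1/3}n^{2/3}s^{1/3})$ incidences whenever that term exceeds $m+n$.

\medskip
So each term of Theorem~\ref{main} is attained, up to $\eps$, wherever it dominates, by a family $T$ of degree at most two in the coordinates $a,b,c,d$.

\section{Applications: Quadrics in four dimensions, and tangent circles}\label{sec:app}

\begin{corollary}\label{quadric}
Consider $m$ points and $n$ lines on a quadric $S\subset\R^4$ that is irreducible over $\mathbb C$, with at most $s$ of the points on any 2-flat. Then the number of incidences satisfies the bound of Theorem~\ref{main}. If the projective closure of $S$ is nonsingular, the term involving $s$ can be dropped.
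\end{corollary}
\pf
Work with the complex projective closure. The lines of $S$ through a smooth point form a one-dimensional family, so $S$ contains a three-dimensional family of lines. Project to 3-space from a generic point outside $S$, and let $T$ be the image of this family. The hyperplane over a $T$-plane cuts $S$ in a surface with a two-dimensional family of lines, that is, in two possibly equal planes. So a $T$-plane contains at most $2s$ of the projected points. A nonsingular quadric threefold contains no plane, and then there are no $T$-planes. $\Box$

\medskip
For the nonsingular quadric of~\cite{SoZ} and $m\ge n$, the bound is $O(m^{2/3+\eps}n^{1/2}+m)$. Up to $\eps$, this closes, in that range, the gap pointed out after \cite[Theorem 6.1]{SS}.

A \emph{directed point} is a point of the plane together with a direction. A circle is tangent to it if it passes through the point in that direction. The following improves the bound $O(m^{3/5}n^{3/5}+m+n)$ of~\cite{SSZ}.

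\begin{corollary}
The number of tangencies between $m$ directed points and $n$ circles in the plane is $O(m^{2/3+\eps}n^{1/2}+m^{1/2}n^{2/3+\eps}+m+n)$, for any $\eps>0$.
\end{corollary}
\pf
Represent a circle by its center and radius, as a point of $\R^3$. The circles tangent to a directed point lie on two lines that make an angle of $45^\circ$ with the horizontal plane. All such lines meet a fixed conic at infinity, and the plane at infinity is the only $T$-plane of this family. Apply Theorem~\ref{main}, which is symmetric in $m$ and $n$ when $s=0$. $\Box$

\medskip\noindent{\bf Remark.}
Theorem~\ref{main} is optimal, up to $\eps$, as a statement about all three-dimensional families. It need not be optimal for each individual family. In particular, for the nonsingular quadric with $m<n$, we narrow but do not close the gap to $m^{2/3}n^{1/2}$. Closing it is closely tied to the conjecture that $n$ circles have $O(n^{4/3})$ points of tangency (see~\cite{MO}), for which our results do not improve the bound $O(n^{3/2})$ of Ellenberg, Solymosi and Zahl~\cite{ESZ}. We also do not know whether the $\eps$ can be removed.

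\end{document}
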